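\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{theo}[lemma]{Theorem}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\G}{\mathbf G}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{Bounded classes of Lie groups made discrete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bounded cohomology, flat bundles, Gromov norm, Bloch group, algebraic $K$-theory, arithmetic groups}
\subjclass[2020]{Primary: 55R40, 20J06; Secondary: 19D55, 22E41, 11G55}

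\begin{abstract}
Let $G$ be a classical simple Lie group. We determine all the bounded classes in $H^n(BG^\delta,\R)$ when the real rank of $G$ is large compared with $n$, and for $G=\SL_N(\C)$ when $n\le N+1$. They are the limits of Galois conjugates of continuous bounded classes. In degree three this computes the Gromov norm on the whole Bloch group of $\C$, and it identifies the bounded classes of $\SL_N(\C)^\delta$ with the odd measures on the absolute Galois group of $\Q$.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a Lie group, and write $G^\delta$ for the same group made discrete. The elements of $H^n(BG^\delta,\R)$ are the real characteristic classes of flat $G$-bundles. For such a class $\alpha$, let $\|\alpha\|_\infty\in[0,\infty]$ be the infimum of the sup norms of the cocycles representing it, and call $\alpha$ \emph{bounded} if this number is finite. Dually, $H_n(BG^\delta,\R)$ carries Gromov's $\ell^1$-seminorm $\|\cdot\|_1$. Each bounded class gives a Milnor--Wood inequality
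\[
|\langle f^*\alpha,[M]\rangle|\le\|\alpha\|_\infty\cdot\|[M]\|_1
\]
for flat bundles $f:M\to BG^\delta$ over closed oriented $n$-manifolds.

Much is known about classes that come from the topology of $G$. Gromov \cite{Gr} proved that the classes coming from $BG$ are bounded when $G$ is algebraic, and Chatterji, Cornulier, Mislin and Pittet \cite{CCMP} characterized the connected Lie groups with this property. Dupont \cite{Du} raised the corresponding question for the continuous cohomology $H^*_c(G,\R)$ of a semisimple group.

This paper treats the converse problem: to find \emph{all} the bounded classes, or equivalently to compute $\|\cdot\|_1$ on $H_n(BG^\delta,\R)$. The obstacle is that this homology is not known. With finite coefficients it is the subject of Milnor's conjecture \cite{Mi}. With rational coefficients, already $H_3(B\SL_2(\C)^\delta,\Q)$ is only conjectured to be countable. Moreover, bounded classes need not be continuous, since they can be twisted by automorphisms of the field $\C$. We show that in a stable range this twisting accounts for everything.

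By a \emph{classical group} we mean a non-compact simple Lie group among
\begin{gather*}
\SL_N(\R),\quad \SL_N(\C),\quad \SL_N(\mathbb H),\quad \mathrm{Sp}_{2N}(\R),\quad \mathrm{Sp}_{2N}(\C),\\
\mathrm{Spin}(p,q),\quad \mathrm{Spin}_N(\C),\quad \mathrm{Spin}^*(2N),\quad \mathrm{SU}(p,q),\quad \mathrm{Sp}(p,q).
\end{gather*}
We write it as $G=\G(\R)$, where $\G$ is the usual simply connected $\Q$-group. Thus the defining form has the same Witt index over $\Q$ and over $\R$, and the complex groups are obtained by restriction of scalars from $\Q(i)$. Put $G_\C=\G(\C)$. A tuple $\sigma=(\sigma_1,\dots,\sigma_r)$ of field automorphisms of $\C$ defines a homomorphism
\[
\rho_\sigma:G^\delta\to G\times G_\C^r,\qquad g\mapsto(g,\sigma_1g,\dots,\sigma_rg).
\]
Let
\[
\mathcal C^n(G)=\{\rho_\sigma^*a\;;\ r\ge0,\ \sigma\in\Aut(\C)^r,\ a\in H^n_c(G\times G_\C^r,\R),\ \|a\|_\infty\le1\},
\]
where $\|a\|_\infty$ is computed with continuous cocycles.

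\begin{theo}\label{intro}
For every $n\ge1$ there is an integer $r(n)$ with the following property. Let $G$ be a classical group of real rank at least $r(n)$, or let $G=\SL_N(\C)$ with $N\ge\max(2,n-1)$.
\begin{enumerate}
\item Every $z\in H_n(BG^\delta,\R)$ satisfies
\[
\|z\|_1=\max\{\langle\alpha,z\rangle\;;\ \alpha\in\mathcal C^n(G)\}.
\]
\item The set of $\alpha\in H^n(BG^\delta,\R)$ with $\|\alpha\|_\infty\le1$ is the closure of $\mathcal C^n(G)$ for the topology of pointwise convergence on $H_n(BG^\delta,\R)$.
\end{enumerate}
\end{theo}

Every simple Lie group of real rank at least $9$ is locally isomorphic to a classical group, and dividing by the centre preserves $\|\cdot\|_1$ \cite{Gr}. So the theorem computes the seminorm for all connected simple Lie groups of large real rank.

In degree three the answer is explicit. Let $v_3$ be the volume of the regular ideal tetrahedron. Let $\beta_N\in H^3_c(\SL_N(\C),\R)$ be the Borel class, normalized to restrict to the hyperbolic volume class on the upper left $\SL_2(\C)$. For $z\in H_3(B\SL_N(\C)^\delta,\R)$ and $\sigma\in\Aut(\C)$ put
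\[
\vol_z(\sigma)=\langle\beta_N,\sigma_*z\rangle,\qquad c_N=\frac{N(N^2-1)}6\,v_3 .
\]
Let $\Omega=\operatorname{Gal}(\Qb/\Q)$, with $\Qb\subset\C$. A function or measure on $\Omega$ is \emph{odd} if left multiplication by complex conjugation changes its sign.

\begin{theo}\label{three}
Let $N\ge2$. For every $z\in H_3(B\SL_N(\C)^\delta,\R)$ the function $\vol_z$ factors through a locally constant odd function on $\Omega$, and
\[
\|z\|_1=\frac1{c_N}\max_{\sigma}|\vol_z(\sigma)|.
\]
The bounded classes in $H^3(B\SL_N(\C)^\delta,\R)$ are exactly the functionals $z\mapsto\int_\Omega\vol_z\,d\mu$, where $\mu$ is an odd signed Radon measure. The class determines $\mu$, and its norm is $c_N\,|\mu|(\Omega)$.
\end{theo}

For a field $F$, let $\mathcal P(F)$ be the $\Q$-vector space with generators $[t]$, $t\in F\setminus\{0,1\}$, subject to the five-term relation. The rational Bloch group $\mathcal B(F)\subset\mathcal P(F)$ is the kernel of $[t]\mapsto t\wedge(1-t)$. The Gromov norm of $\xi\in\mathcal B(\C)$ is
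\[
\nu(\xi)=\inf\Big\{\sum|q_j|\;;\ \xi=\sum q_j[t_j],\ q_j\in\Q\Big\}.
\]
The \emph{rigidity conjecture} asserts that $\mathcal B(\Qb)\to\mathcal B(\C)$ is onto; see \cite{Ne}. Let $D$ be the Bloch--Wigner dilogarithm.

\begin{coro}\label{bloch}
Every $\xi\in\mathcal B(\C)$ satisfies
\[
\nu(\xi)=\frac1{v_3}\max_{\sigma\in\Aut(\C)}|D(\sigma\xi)|.
\]
The rigidity conjecture holds if and only if $\nu(\xi)>0$ for all $\xi\ne0$.
\end{coro}

The following cases were known. Matsumoto and Morita \cite{MM} showed that the bounded classes of degree two of $\SL_2(\R)^\delta$ are the multiples of the Euler class. Bloch \cite{Bl} showed that the \emph{measurable} solutions of the five-term equation are the multiples of $D$. Neumann and Yang observed that the Gromov--Thurston argument gives $\nu=\vol(M)/v_3$ on the Bloch invariant of a hyperbolic $3$-manifold $M$; see \cite{Ne,NY}. The closest results are those of Monod \cite{Mo2,Mo3} and of Bucher and Monod \cite{BM} on $S$-arithmetic groups. For cycles with algebraic entries our formula follows from \cite{Mo2}, and we claim no novelty for that step. The new point is the passage to cycles with transcendental entries, where no lattice is available.

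As in \cite{CCMP}, boundedness is decided on the side of homology. There this is done in degree two, through the stable commutator length of central elements. Such an element is split into a solvable part, whose stable length vanishes, and a semisimple part, whose stable length is controlled. The Hahn--Banach theorem then produces the cocycles. We split a homology class of any degree into two parts. One is carried by an $S$-arithmetic lattice, and the seminorm of the other is shown to vanish using the generalized Jacobian of a curve. The Jacobian enters as in Suslin's rigidity theorem \cite{Su1}, but we use its finite dimension where Suslin uses its divisibility.

We do not know whether Theorem \ref{intro} holds outside the stated range, and we do not prove the rigidity conjecture. Our results describe the image of bounded cohomology in ordinary cohomology, and say nothing about the kernel.

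Section 2 states a decomposition theorem for homology classes (Theorem \ref{main}) and derives Theorem \ref{intro} from it. Section 3 treats classes defined over number fields. Section 4 contains the central estimate, a bound on the complexity of the multiples of a class. Theorem \ref{main} is proved in Section 5, and Section 6 deals with degree three.

\section{Null classes and algebraic classes}

From now on, the homology and cohomology of a group are those of the discrete group, computed with the bar complex. The subscripts $b$, $c$ and $cb$ indicate bounded, continuous and continuous bounded cohomology. Homomorphisms do not increase $\|\cdot\|_1$. We call a homology class \emph{null} if its seminorm is zero.

\begin{lemma}\label{HB}
Let $\Gamma$ be a group.
\begin{enumerate}
\item A class $\alpha\in H^n(\Gamma,\R)$ has $\|\alpha\|_\infty\le1$ if and only if $|\langle\alpha,z\rangle|\le\|z\|_1$ for all $z\in H_n(\Gamma,\R)$.
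\item For each $z\in H_n(\Gamma,\R)$ there is a cocycle $c$ with $\sup|c|\le1$ and $\langle c,z\rangle=\|z\|_1$.
\item A surjection $\Gamma\to\Gamma'$ with finite kernel induces an isometric isomorphism in rational and in real homology.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma 5.1]{CCMP}. A functional on $H_n(\Gamma,\R)$ dominated by $\|\cdot\|_1$ gives a functional of norm at most $1$ on the cycles. A Hahn--Banach extension of it to all chains vanishes on boundaries, so it is a cocycle bounded by $1$. This proves one implication in (1), and the other is clear. For (2), first extend the functional $tz\mapsto t\|z\|_1$ from $\R z$ to $H_n(\Gamma,\R)$. In (3), the inverse map is induced by sending a simplex to the average of its lifts, in the homogeneous bar complex.
\end{proof}

Let $\R_0=\R\cap\Qb$. For a classical group $G$, a class in the homology of $G$ is \emph{algebraic} if it comes from the homology of $\G(\R_0)$. For $G=\SL_N(\C)$ this subgroup is $\SL_N(\Qb)$.

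\begin{theo}\label{main}
Let $G$ and $n$ be as in Theorem \ref{intro}.
\begin{enumerate}
\item Every class in $H_n(G,\Q)$ is the sum of an algebraic class and a null class.
\item For every algebraic class $z\in H_n(G,\R)$ there is $\alpha\in\mathcal C^n(G)$ with $\langle\alpha,z\rangle\ge\|z\|_1$.
\end{enumerate}
\end{theo}

Let us deduce Theorem \ref{intro}. Every $\alpha\in\mathcal C^n(G)$ has $\|\alpha\|_\infty\le1$, so $\langle\alpha,z\rangle\le\|z\|_1$. By linearity, the decomposition in (1) also holds with real coefficients. Write $z=z_0+z_1$ with $z_0$ algebraic and $z_1$ null, and choose $\alpha$ for $z_0$ as in (2). Then
\[
\langle\alpha,z\rangle=\langle\alpha,z_0\rangle\ge\|z_0\|_1=\|z\|_1,
\]
which is the first assertion. The set $\mathcal C^n(G)$ is symmetric. It is also convex, because two tuples of automorphisms can be concatenated. By the first assertion its polar is $\{z\;;\ \|z\|_1\le1\}$. The second assertion now follows from the bipolar theorem and Lemma \ref{HB}(1).

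\section{Classes defined over a number field}

We use the following special case of Monod's theorem on irreducible lattices. The range proved in \cite{Mo2} is larger.

\begin{theo}[Monod \cite{Mo2}]\label{monod}
Let $k$ be a number field and let $\G$ be a simply connected, almost $k$-simple, $k$-isotropic group. Let $S$ be a finite set of places containing the archimedean ones. Put $\Gamma=\G(\mathcal O_{k,S})$ and $L=\prod_{v\in S}\G(k_v)$. Then the restriction $H^n_{cb}(L,\R)\to H^n_b(\Gamma,\R)$ is bijective for $n<|S|$.
\end{theo}

Here $\Gamma$ is a lattice in $L$, irreducible by strong approximation \cite{PR}. The restriction map is isometric, since averaging over $L/\Gamma$ gives a left inverse of norm at most $1$ \cite[Section 8.6]{Mo1}.

\begin{prop}\label{arith}
Let $G$ be any classical group and let $n\ge1$. For every algebraic class $z\in H_n(G,\R)$ there is $\alpha\in\mathcal C^n(G)$ with $\langle\alpha,z\rangle\ge\|z\|_1$.
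\end{prop}

\begin{proof}
Represent $z$ by a cycle $\zeta$ whose entries lie in $\G(k_0)$, for a number field $k_0\subset\R$. By weak approximation there is a positive $t\in k_0$ that is negative under every other real embedding of $k_0$. Put $k=k_0(\sqrt t)\subset\R$. Every real embedding of $k$ then restricts to the inclusion on $k_0$. The group $\G$ is $k$-isotropic, and it is almost $k$-simple because $G$ is simple.

Choose $S$ with $|S|>n$ so large that the entries of $\zeta$ lie in $\Gamma=\G(\mathcal O_{k,S})$. Let $z'\in H_n(\Gamma,\R)$ be the class of $\zeta$. As $\Gamma\subset G$, we have $\|z'\|_1\ge\|z\|_1$. By Lemma \ref{HB}(2) and Theorem \ref{monod}, there is $c\in H^n_{cb}(L,\R)$ of seminorm at most $1$ with $\langle c|_\Gamma,z'\rangle=\|z'\|_1$.

Write $L=L_\infty\times L_f$, where $L_\infty=G^{r_1}\times G_\C^{r}$ collects the archimedean places. The real continuous cohomology of a $p$-adic semisimple group vanishes in positive degrees. Hence the projection induces an isomorphism $H^n_c(L_\infty,\R)\cong H^n_c(L,\R)$ \cite[Chapters X and XII]{BW}, whose inverse is restriction to $L_\infty$. Therefore the image of $c$ in $H^n_c(L,\R)$ is the pullback of a class $a'\in H^n_c(L_\infty,\R)$ with $\|a'\|_\infty\le1$.

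Let $a$ be the restriction of $a'$ to $G\times G_\C^r$, with $G$ embedded diagonally in $G^{r_1}$. Extend the embeddings $k\to\C$ defining the $r$ complex places to automorphisms $\sigma_1,\dots,\sigma_r$ of $\C$. On $\G(k_0)$, the map to $L_\infty$ is $\rho_\sigma$ followed by this diagonal embedding. Thus $\alpha=\rho_\sigma^*a$ satisfies $\langle\alpha,z\rangle=\|z'\|_1\ge\|z\|_1$.
\end{proof}

\section{An upper bound for the complexity of multiples}

Let $\N=\{1,2,\dots\}$. We denote by $\ev_m$ the $m$-th coordinate of $\R^\N$ or $\C^\N$, as well as the maps it induces. A single cycle over $\R^\N$ gives a sequence of cycles over $\R$ of bounded $\ell^1$-norm, and this is how we will bound the multiples of a class. Bounds on the length of bar chains were used to pass between fields by Beke \cite{Be}, in connection with the Friedlander--Milnor conjecture.

We begin in algebraic $K$-theory. The first lemma is the reciprocity step of \cite{Su1}.

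\begin{lemma}\label{recip}
Let $X$ be a smooth connected affine complex curve with smooth completion $\overline X$, and let $b\in K_j(\C[X])$. For $p\in X$, write $b(p)\in K_j(\C)$ for the image of $b$ under evaluation at $p$. If a rational function $f$ takes the value $1$ at every point of $\overline X\setminus X$, then
\[
\sum_{p\in X}\ord_p(f)\,b(p)=0 .
\]
\end{lemma}

\begin{proof}
Consider Quillen's localization sequence for $\overline X$ \cite{Qu}, followed by the push-forward $K_j(\overline X)\to K_j(\C)$. It shows that the residue maps $\partial_p:K_{j+1}(\C(X))\to K_j(\C)$, $p\in\overline X$, add up to zero. We apply this to the product $\{f\}\cdot b$.

Each $\partial_p$ is linear over the $K$-theory of the local ring $\mathcal O_p$, up to signs depending only on degrees. If $p\in X$, then $b$ comes from $K_j(\mathcal O_p)$, and the residue is $\ord_p(f)\,b(p)$ up to a sign independent of $p$. If $p\notin X$, then $\{f\}$ comes from $K_1(\mathcal O_p)$, and the residue is $\pm\{f(p)\}\cdot\partial_pb=0$.
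\end{proof}

\begin{prop}\label{jac}
Let $j\ge1$ and $b\in K_j(\C)$. There are $b_0\in K_j(\Qb)$ and $B\in K_j(\C^\N)$ such that
\[
\ev_m(B)=m(b-b_0)\quad\text{in }K_j(\C),\text{ for all }m\in\N .
\]
\end{prop}

\begin{proof}
The class $b$ comes from $K_j(A)$ for a finitely generated $\Qb$-subalgebra $A\subset\C$. We may assume $A\neq\Qb$. Choose a $\Qb$-algebra homomorphism $A\to\Qb$, and let $b_0$ be the resulting image. This homomorphism and the inclusion $A\subset\C$ are two points of the irreducible complex variety $\operatorname{Spec}(A\otimes_{\Qb}\C)$. They lie on an irreducible curve \cite[\S6]{Mu}. Normalizing it, we obtain a smooth connected affine curve $X$, points $x,y\in X$, and a class $\tilde b\in K_j(\C[X])$ with $\tilde b(x)=b$ and $\tilde b(y)=b_0$.

Let $g$ be the genus of $\overline X$, let $Y=\overline X\setminus X$, and put $d=2g+|Y|$. The divisor $\Delta_m=mx-my+dy$ has degree $d$, so $\Delta_m-Y$ has degree $2g$ and $H^1(\overline X,\mathcal O(\Delta_m-Y))=0$. The evaluation map $H^0(\overline X,\mathcal O(\Delta_m))\to\C^Y$ is therefore onto. Choose a section $f_m$ equal to $1$ on $Y$. The divisor $\Delta_m+\operatorname{div}f_m$ is effective, has degree $d$, and avoids $Y$. Write it as $x_{1,m}+\dots+x_{d,m}$. Lemma \ref{recip} gives
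\[
m(b-b_0)=\sum_{l=1}^d\big(\tilde b(x_{l,m})-\tilde b(y)\big).
\]
The number $d$ does not depend on $m$. Define ring homomorphisms $\phi_l,\psi:\C[X]\to\C^\N$ by $\phi_l(h)=(h(x_{l,m}))_m$ and $\psi(h)=(h(y))_m$. Then $B=\sum_{l}(\phi_{l*}\tilde b-\psi_*\tilde b)$ has the required property.
\end{proof}

We now transfer this to group homology. For the rest of the section, homology has rational coefficients, $R$ denotes a commutative $\R_0$-algebra, and $R[i]=R\otimes_{\R_0}\Qb$. Thus $\R[i]=\C$ and $\R^\N[i]=\C^\N$. We attach to $G$ two group-valued functors, a natural homomorphism $s:E(R)\to E_\infty(R)$, and a natural subspace $M(R)\subset H_n(E_\infty(R))$. All of them commute with filtered colimits in $R$.

\smallskip
\noindent
\emph{Case A: $G=\SL_N(\C)$ and $n\le N+1$.} Put $E(R)=\GL_N(R[i])$ and $E_\infty(R)=\GL(R[i])$, with $s$ the stabilization. If $n\le N$, put $M(R)=0$. If $n=N+1$, let $M(R)$ be spanned by the Hurewicz images of the products $\{u_1\}\cdots\{u_n\}\in K_n(R[i])$, where the $u_l$ are units.

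\smallskip
\noindent
\emph{Case B: $G$ is any classical group of large real rank.} The group $\G$ is defined by a free module $V$ with a non-degenerate $\varepsilon$-hermitian form over a $\Q$-algebra with involution $\Lambda$. Here $\Lambda$ is $\Q$, $\Q(i)$ or the rational Hamilton quaternions. For the groups $\SL_N$, it is the product of one of these with its opposite algebra, with the exchange involution. The Witt index of $V$ is at least half the real rank of $G$.

Let $E(R)$ be the commutator subgroup of the isometry group $U(V\otimes R)$. Then $E(\R)$ is the image of $G$ in $U(V\otimes\R)$. Let $\mathsf H$ be the hyperbolic plane, and let $E_\infty(R)$ be the commutator subgroup of $\varinjlim_gU(\mathsf H^g\otimes R)$. Write $V^-$ for $V$ with the opposite form. An isometry $V\oplus V^-\cong\mathsf H^{\operatorname{rank}V}$ defines $s$. Put $M(R)=0$.

\smallskip
In both cases let $\pi_j(R)=\pi_j(BE_\infty(R)^+)\otimes\Q$. The next lemma collects the known facts we need.

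\begin{lemma}\label{facts}
There is an integer $r(n)$ such that the following statements hold in Case A, and in Case B when $G$ has real rank at least $r(n)$.
\begin{enumerate}
\item $H_*(E_\infty(R))$ is a graded commutative algebra, naturally in $R$. It is generated by the Hurewicz images of the groups $\pi_j(R)$.
\item For each $j\ge1$ there are finitely many homomorphisms $\theta:K_j(R[i])\to\pi_j(R)$, natural in $R$, such that $\pi_j(\R)$ is spanned by the subgroups $\theta(K_j(\C))$ and the image of $\pi_j(\R_0)$.
\item If $F\supset\R_0$ is a real closed field, then $s_*$ is injective on $H_n(E(F))$, and
\[
H_n(E_\infty(F))=s_*H_n(E(F))\oplus M(F).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Block sum makes $BE_\infty(R)^+$ a connected, homotopy associative and homotopy commutative $H$-space. In Case B it is the universal cover of the plus construction on the stable unitary group. The claim is then the Milnor--Moore theorem \cite{MiMo}.

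(2) In Case A we have $\pi_j(R)=K_j(R[i])\otimes\Q$. In Case B we have $\pi_1=0$, so let $j\ge2$. The algebra $\Lambda\otimes\Qb$ is a product of matrix algebras. Hence $K_j(\Lambda\otimes R[i])$ is naturally a finite sum of copies of $K_j(R[i])$. Let the maps $\theta$ be the restrictions to these copies of the composition
\[
K_j(\Lambda\otimes R[i])\longrightarrow K_j(\Lambda\otimes R)\longrightarrow\pi_j(R)
\]
of the transfer and the hyperbolic map. The transfer is rationally onto, because extension of scalars followed by the transfer is multiplication by $2$.

Let $F$ be $\R_0$ or $\R$, so that $\Lambda\otimes F$ is semisimple. Karoubi's theorem \cite{Ka} (see also \cite{Sc}) describes the cokernel of $K_j(\Lambda\otimes F)\otimes\Q\to\pi_j(F)$. It is zero for odd $j$. For even $j$ it is naturally the rationalized Witt group of $(-1)^{j/2}\varepsilon$-hermitian forms over $\Lambda\otimes F$. Such forms are classified by rank and signature, so the inclusion $\R_0\subset\R$ induces an isomorphism of these cokernels. This proves (2).

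(3) In Case A we use three results about an infinite field $K$, applied to $K=F[i]$.
\begin{itemize}
\item The map $H_n(\GL_N(K))\to H_n(\GL(K))$ is bijective for $n\le N$ \cite{Su2}.
\item The cokernel of $H_n(\GL_{n-1}(K))\to H_n(\GL(K))$ is $K_n^M(K)\otimes\Q$. The composition of the Hurewicz map on symbols with the projection to this cokernel is multiplication by $\pm(n-1)!$ \cite{Su2}.
\item The map $H_n(\GL_{n-1}(K))\to H_n(\GL_n(K))$ is injective \cite{GKR}. For $n=3$ this is in \cite{EV}.
\end{itemize}
Together they give (3).

In Case B we use Friedrich's stability theorem \cite{Fr}. It states that $U(W)\to U(W\oplus\mathsf H)$ induces an isomorphism on $H_n$ of the commutator subgroups once the Witt index of $W$ exceeds a bound depending only on $n$ and on the unitary stable rank of the ring. The ring $\Lambda\otimes F$ is semisimple, so its unitary stable rank is at most $2$. Choose $r(n)$ so that the Witt index of $V$ exceeds the bound. In the chain
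\[
V\subset V\oplus V^-\subset V\oplus V^-\oplus V\subset V\oplus V^-\oplus V\oplus V^-,
\]
each composition of two consecutive inclusions adds hyperbolic planes. It therefore induces an isomorphism on $H_n$ of the commutator subgroups, and so each of the three inclusions does too. Stabilizing $V\oplus V^-$ further shows that $s_*$ is bijective on $H_n(E(F))$.
\end{proof}

Call a class $v\in H_j(E_\infty(\R))$ \emph{negligible} if there is $w\in H_j(E_\infty(\R^\N))$ with $\ev_m(w)=mv$ for all $m\in\N$.

\begin{lemma}\label{stable}
Every class in $H_n(E_\infty(\R))$ is the sum of a class coming from $E_\infty(\R_0)$ and a negligible class.
\end{lemma}

\begin{proof}
The negligible classes of each degree form a vector space. Together they form an ideal $\mathcal I$. Indeed, let $\iota:\R\to\R^\N$ be the diagonal. If $\ev_m(w)=mv$, then $\ev_m(w\cdot\iota_*u)=m\,v\cdot u$ for every class $u$. The image $\mathcal A$ of $H_*(E_\infty(\R_0))$ is a subalgebra, so $\mathcal A+\mathcal I$ is a graded subalgebra.

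Let $h$ be the Hurewicz map. By Lemma \ref{facts}(1) and (2), it suffices to show that $h\theta(b)\in\mathcal A+\mathcal I$ for $b\in K_j(\C)$. Take $b_0$ and $B$ as in Proposition \ref{jac}. By naturality, $h\theta(b_0)\in\mathcal A$ and
\[
\ev_m\big(h\theta(B)\big)=m\cdot h\theta(b-b_0).
\]
Thus $h\theta(b-b_0)\in\mathcal I$.
\end{proof}

The seminorm may drop under stabilization, so we have to bring this estimate back to the group $E(\R)$.

\begin{prop}\label{unstable}
For every $z\in H_n(E(\R))$ there are $z_0\in H_n(E(\R_0))$ and a constant $C$ such that $\|m(z-z_0)\|_1\le C$ in $H_n(E(\R))$ for infinitely many $m\in\N$. In particular, $z-z_0$ is null.
\end{prop}

\begin{proof}
Apply Lemma \ref{stable} to $s_*z$, and then Lemma \ref{facts}(3) with $F=\R_0$. We obtain
\[
s_*(z-z_0)=u+v,
\]
where $z_0\in H_n(E(\R_0))$, $u\in M(\R)$, and $v$ is negligible. Choose $w\in H_n(E_\infty(\R^\N))$ with $\ev_m(w)=mv$.

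Let $\mathcal U$ be a non-principal ultrafilter on $\N$. The ultrapower $F=\varinjlim_{T\in\mathcal U}\R^T$ is a real closed field. By Lemma \ref{facts}(3), the image of $w$ over $F$ lies in $s_*H_n(E(F))+M(F)$. Our functors commute with filtered colimits, so such a decomposition already exists over $\R^T$ for some $T\in\mathcal U$:
\[
w|_T=s_*w'+w'',\qquad w'\in H_n(E(\R^T)),\quad w''\in M(\R^T).
\]
Evaluation at $m\in T$ gives
\[
s_*\big(m(z-z_0)-\ev_m(w')\big)=mu+\ev_m(w'')\in M(\R).
\]
By Lemma \ref{facts}(3) with $F=\R$, it follows that $m(z-z_0)=\ev_m(w')$. The seminorm of this class is at most $\|w'\|_1$, and $T$ is infinite.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Assertion (2) is Proposition \ref{arith}. For (1), let $r(n)$ be as in Lemma \ref{facts}, and let $\overline G=\operatorname{Ad}(G)$. In both Case A and Case B, the group $E(\R)$ acts by conjugation on the Lie algebra of $G$, with image $\overline G$. The adjoint representation thus factors as
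\[
G\longrightarrow E(\R)\longrightarrow\overline G .
\]

Let $z\in H_n(G,\Q)$. Apply Proposition \ref{unstable} to its image in $H_n(E(\R),\Q)$ and push the result to $\overline G$. This gives $\operatorname{Ad}_*z=\bar z_0+\bar z_1$, where $\bar z_1$ is null and $\bar z_0$ comes from the image $\overline\Gamma\subset\overline G$ of $E(\R_0)$.

The elements of $\overline\Gamma$ are matrices with algebraic entries, and $\operatorname{Ad}$ is a morphism with finite fibres defined over $\Q$. Hence the preimage $\Gamma$ of $\overline\Gamma$ in $G$ is contained in $\G(\R_0)$. By Lemma \ref{HB}(3) applied to $\Gamma\to\overline\Gamma$, the class $\bar z_0$ lifts to an algebraic class $z_0\in H_n(G,\Q)$. The same lemma applied to $G\to\overline G$ gives $\|z-z_0\|_1=\|\bar z_1\|_1=0$.
\end{proof}

\section{Degree three}

We use three known results.

\begin{enumerate}
\item[(a)] The space $H^3_c(\SL_N(\C),\R)$ is spanned by $\beta_N$, and $\|\beta_N\|_\infty=c_N$ (Bucher, Burger and Iozzi \cite{BBI}).
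\item[(b)] Send a simplex $(g_0,\dots,g_3)$ to the cross-ratio of the points $g_j\infty\in\mathbb P^1(\C)$, or to $0$ if two of them coincide. This induces an $\Aut(\C)$-equivariant isomorphism $H_3(\SL_2(\C),\Q)\cong\mathcal B(\C)$, under which $\beta_2$ corresponds to $D$ (Bloch and Wigner; see \cite{DS}).
\item[(c)] For a number field $k$, the map $\xi\mapsto(D(\sigma\xi))_\sigma$ is an isomorphism from $\mathcal B(k)\otimes_\Q\R$ onto the space of functions on $\operatorname{Hom}(k,\C)$ that are odd under complex conjugation (Borel \cite{Bo} and Suslin \cite{Su3}; see \cite{NY}).
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{three}]
Let $G=\SL_N(\C)$. Theorems \ref{intro} and \ref{main} apply, because $3\le N+1$. Write $z=z_0+z_1$ with $z_0$ algebraic and $z_1$ null. Every $\sigma_*z_1$ is null and $\beta_N$ is bounded, so $\vol_z=\vol_{z_0}$. Hence $\vol_z(\sigma)$ depends only on the restriction of $\sigma$ to some number field. Complex conjugation reverses the orientation of hyperbolic $3$-space, so it changes the sign of $\beta_N$, and $\vol_z$ is odd.

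By (a), $|\vol_z(\sigma)|\le c_N\|z\|_1$. For the reverse inequality, note that $G_\C=G\times G$. So each $\rho_\sigma$ is a homomorphism $G\to G^m$ whose components are given by automorphisms $\tau_1,\dots,\tau_m$ of $\C$. Since $H^1_c(G,\R)=H^2_c(G,\R)=0$, every class in $H^3_c(G^m,\R)$ has the form
\[
a=\sum_jt_j\operatorname{pr}_j^*\beta_N .
\]
Pull $a$ back by the continuous homomorphism $G\to G^m$ whose $j$-th component is $g$ if $t_j\ge0$ and $\bar g$ if $t_j<0$. The result is $(\sum|t_j|)\beta_N$, so $\|a\|_\infty\ge c_N\sum|t_j|$. When $\|a\|_\infty\le1$ we get
\[
\langle\rho_\sigma^*a,z\rangle=\sum_jt_j\vol_z(\tau_j)\le\frac1{c_N}\max_\tau|\vol_z(\tau)|.
\]
Theorem \ref{intro}(1) now gives the formula for $\|z\|_1$.

By (b) and (c), every locally constant odd function on $\Omega$ equals $\vol_z$ for some class $z$ coming from $\SL_2(\C)$. The quotient of $H_3(G,\R)$ by the null classes is therefore the space of these functions, with $1/c_N$ times the sup norm. This space is dense in the space of continuous odd functions. Its dual is thus the space of odd signed Radon measures, with $c_N$ times the total variation. By Lemma \ref{HB}(1), this dual is isometric to the space of bounded classes.
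\end{proof}

\begin{proof}[Proof of Corollary \ref{bloch}]
Let $z\in H_3(\SL_2(\C),\Q)$ correspond to $\xi$ under (b). The seminorm of $z$ can be computed with rational cycles, and each simplex is sent to a single generator or to zero. Hence $\nu(\xi)\le\|z\|_1$. Since $|D|\le v_3$, Theorem \ref{three} gives
\[
\frac1{v_3}\max_\sigma|D(\sigma\xi)|\le\nu(\xi)\le\|z\|_1=\frac1{v_3}\max_\sigma|D(\sigma\xi)|.
\]
If the rigidity conjecture holds, then $\xi$ comes from a number field, and $\nu(\xi)=0$ forces $\xi=0$ by (c). Conversely, Theorem \ref{main}(1) writes any $\xi$ as $\xi_0+\xi_1$, where $\xi_0$ comes from $\mathcal B(\Qb)$ and $\nu(\xi_1)=0$. If $\nu$ is a norm, then $\xi=\xi_0$.
\end{proof}

\end{document}
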